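\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Space-time $L^2$ estimates, Rayleigh waves and long time existence for elastic waves in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

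\begin{abstract}
This paper treats 3-D nonlinear elastic waves in a half-space with a traction-free boundary. We begin by splitting linear waves into body waves and Rayleigh waves, and we prove weighted space-time estimates for each family, following the approach of Hidano and Zha to the Cauchy problem. With these estimates we show that smooth compactly supported data of size $\ep$ give a smooth solution up to time $\kappa\ep^{-2}$, for every isotropic hyperelastic material with positive Lam\'e constants. The local theory gives only $\kappa\ep^{-1}$. We then determine the constant. The body waves evolve linearly, the Rayleigh wave follows a nonlocal amplitude equation in the slow time $\ep\sqrt t$, and the lifespan satisfies $\liminf\ep^2T_\ep\ge\tau_*^2$, where $\tau_*$ is the existence time of the amplitude. If $\tau_*<\infty$, then $\tau_*^2\ep^{-2}$ is asymptotically the time at which the $O(\ep)$ energy bound is lost and $\int\|\nabla^2u\|_{L^\infty}dt$ ceases to be bounded uniformly in $\ep$. This happens for generic data and an open set of materials, some of which satisfy the null condition.\\
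\emph{keywords}: Elastic waves; Keel-Smith-Sogge type estimates; traction-free boundary; Rayleigh waves; lifespan
\end{abstract}

\section{Introduction and main results}
Weighted space-time $L^2$ estimates of Keel-Smith-Sogge (KSS) type \cite{KSS} give long time existence for nonlinear waves with few vector fields. Zha \cite{Zha} and Hidano and Zha \cite{HZ} brought them to elasticity. Their idea is to separate the wave families by the Hodge decomposition, to prove a weighted space-time estimate for each family, and to handle the nonlocal projections through the divergence form of the nonlinearity and the boundedness of Riesz transforms. Weighted Sobolev inequalities then give almost global existence in $\R^3$, with no use of the scaling operator.

We apply this idea to a half-space with a traction-free boundary, which is the basic setting of seismology. The boundary converts pressure and shear waves into each other and removes two of the three rotations. It also carries Rayleigh waves, which decay only like $t^{-1/2}$. We replace the Hodge decomposition by the decomposition into body waves and Rayleigh waves, and we take the weight to be a power of the depth. Body waves satisfy a KSS type estimate with a negative power, and Rayleigh waves satisfy a space-time estimate with the opposite power. Paired through the divergence form, these two estimates show that the families decouple. We use only time translation, horizontal translations and one rotation. The outcome is existence up to time $\kappa\ep^{-2}$, the asymptotic form of the solution, and the exact time up to which it stays uniformly small.

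Let us recall what is known about the lifespan. In $\R^3$, John \cite{John88} proved existence up to time $\exp(\kappa/\ep)$; see also \cite{KS,Zha,HZ}. Kubo \cite{Kubo} studied the constant $\kappa$, in the spirit of the work of John \cite{John87} and H\"ormander \cite{Hor} on scalar equations. Agemi \cite{Agemi} and Sideris \cite{Sid} proved global existence under the null condition. Metcalfe \cite{Met} and Metcalfe and Thomases \cite{MT} treated the exterior of a clamped obstacle. For the traction-free condition there is the local theory of Shibata and Nakamura \cite{SN}, whose natural time scale is $\ep^{-1}$. We know of no earlier result in the half-space that goes beyond this scale.

Amplitude equations for nonlinear Rayleigh waves were derived formally by Lardner \cite{Lar}, Parker and Talbot \cite{PT} and Hunter \cite{Hun89}. See \cite{HIZ} for a model kernel, \cite{SHIZ} for cylindrical waves, \cite{BC} for the variational form used below, and \cite{Hun06,Ben} for local well-posedness. The rigorous results closest to ours are those of Coulombel and Williams \cite{CW} for pulses in 2-D and of Wheeler and Williams \cite{WW} for wavetrains in any dimension. They concern waves with a planar phase, on times comparable to the inverse of the amplitude. Here the data are arbitrary, the Rayleigh wave emerges by dispersion, and the time is of order $\ep^{-2}$.

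The rest of this section states the results. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 2, 3 and 4. Section 5 proves an auxiliary criterion which shows that the time scale is optimal.

\subsection{Space-time estimates for linear elastic waves in a half-space}
Let $\R^3_+=\{x=(x',x_3):x_3>0\}$, $r=|x'|$ and $S_T=[0,T]\times\R^3_+$. We write $\|\cdot\|$ for the norm of $L^2(\R^3_+)$, $\partial=(\partial_t,\nabla)$ and $\la\cdot\ra=(1+|\cdot|^2)^{1/2}$. Fix $\lambda,\mu>0$ and put $c_1^2=\lambda+2\mu$, $c_2^2=\mu$. Let $A$ be the self-adjoint operator on $L^2(\R^3_+;\mathbb C^3)$ defined by the form
\[
\int_{\R^3_+}\lambda|\nabla\cdot v|^2+2\mu|\mathrm{sym}\nabla v|^2\,dx,\qquad v\in H^1 .
\]
Thus $Av=-c_2^2\Delta v-(c_1^2-c_2^2)\nabla\nabla\cdot v$, with zero traction on $x_3=0$. Put $D=A^{1/2}$. Korn's inequality gives $\|Dv\|\simeq\|\nabla v\|$, so the Riesz type transform $\cR=\nabla D^{-1}$ is bounded on $L^2$. We set $\cS f=(f,\cR f)$. For real $v(t,x)$ we write
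\[
[v]=Dv+i\partial_tv,\qquad\text{so that}\quad \partial_tv=\im[v],\quad\nabla v=\re\cR[v].
\]

Let $c_R\in(0,c_2)$ be the Rayleigh speed. It is determined by $(1+\gamma_2^2)^2=4\gamma_1\gamma_2$, where $\gamma_j=(1-c_R^2/c_j^2)^{1/2}$. For $\eta=k\theta\in\R^2$, with $k>0$ and $\theta\in S^1$, the Rayleigh mode is $\Phi_R(x,\eta)=k^{1/2}e^{ix'\cdot\eta}\psi(kx_3,\theta)$, where
\begin{equation}\label{psi}
\psi(z,\theta)=c_\psi\Big((i\theta-\gamma_1e_3)e^{-\gamma_1z}+\frac{2\gamma_1}{1+\gamma_2^2}(e_3-i\gamma_2\theta)e^{-\gamma_2z}\Big)
\end{equation}
and $c_\psi>0$ is fixed by $\int_0^\infty|\psi|^2dz=1$. Define
\[
\cF_Rf(\eta)=\frac1{2\pi}\int_{\R^3_+}f\cdot\overline{\Phi_R(x,\eta)}\,dx,\qquad \Pi_R=\cF_R^*\cF_R,\qquad\Pi_B=I-\Pi_R .
\]
These are the orthogonal projections onto Rayleigh waves and body waves. They commute with $A$, complex conjugation, horizontal translations and rotations about the $x_3$-axis. For functions of $\eta$ we use the norms
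\[
\|g\|_{X^s}^2=\sum_{i+j\le s}\|\la k\ra^i\partial_\theta^jg\|_{L^2(\R^2)}^2 .
\]

\begin{thm}\label{T1}
There is an absolute integer $d$ such that, for all $T>0$, $2<p<\infty$ and bounded intervals $I$,
\begin{align}
\|\la x_3\ra^{-3/4}\cS e^{-itD}\Pi_Bf\|_{L^2(S_T)}&\le CT^{1/4}\|D^{1/4}f\|,\label{KSS}\\
\|\cS e^{-itD}\Pi_Bf\|_{L^p(\R;L^\infty)}&\le C_p\|(1+A)f\|,\label{Str}\\
\|\la x_3\ra^{3/4}\cS e^{-itD}\Pi_Rf\|_{L^1(I;L^\infty)}&\le C|I|^{1/2}\|\cF_Rf\|_{X^d},\label{R1}\\
\|\la x_3\ra^{3/4}\cS e^{-itD}\Pi_Rf\|_{L^2(I;L^\infty)}&\le C(\log(2+|I|))^{1/2}\|\cF_Rf\|_{X^d}.\label{R2}
\end{align}
If $f=Df_0+if_1$ with $f_0,f_1\in C_0^\infty(\R^3_+)$, then
\begin{equation}\label{decay}
\|\cS e^{-itD}\Pi_Bf\|_{L^\infty}\le C_f\la t\ra^{-1}.
\end{equation}
\end{thm}

\subsection{Long time existence for nonlinear elastic wave equations}
Let the stored energy $W(G)$ be a smooth isotropic function of the strain $\mathsf e=\frac12(G+G^T+G^TG)$ near $0$, with
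\[
W=\frac\lambda2(\tr\mathsf e)^2+\mu\tr\mathsf e^2+\frac{\mathsf A}3\tr\mathsf e^3+\mathsf B\tr\mathsf e\,\tr\mathsf e^2+\frac{\mathsf C}3(\tr\mathsf e)^3+O(|\mathsf e|^4).
\]
Fix $u_0,u_1\in C_0^\infty(\R^3_+;\R^3)$ and consider
\begin{equation}\label{IBVP}
\begin{cases}
\partial_t^2u=\nabla\cdot W'(\nabla u)&\text{in }\R^3_+,\\
W'(\nabla u)e_3=0&\text{on }x_3=0,\\
u=\ep u_0,\ \partial_tu=\ep u_1&\text{at }t=0.
\end{cases}
\end{equation}
We use the local theorem of \cite[Theorem 2.4]{SN}, in the form given in \cite[Propositions 3.8, 3.9]{WW}. Compatible data in $H^L\times H^{L-1}$, $L\ge9$, which are small in $W^{1,\infty}\times L^\infty$, give a unique solution in $\bigcap_{j\le L}C^j([0,T];H^{L-j})$. The time $T$ depends only on a bound for the $H^9\times H^8$ norm. Our data vanish near the boundary, so they are compatible to all orders.

Let $T_\ep$ be the maximal existence time of the smooth solution with $\nabla u$ in a fixed small neighborhood of $0$. Since $W\simeq|\mathsf e|^2$ and $|W'|\lesssim|\mathsf e|$, the energy identity on cones shows that $u$ has compact support in $x$, locally uniformly in $t$.

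Let $\widetilde\Omega=x_1\partial_2-x_2\partial_1+U$, where $U=e_1\otimes e_2-e_2\otimes e_1$, and let $Z=(\partial_t,\partial_1,\partial_2,\widetilde\Omega)$. With $Z^\alpha$ an ordered product of $|\alpha|$ of these fields, put
\[
|v|_j=\sum_{|\alpha|\le j}|\partial Z^\alpha v|,\qquad E_j(t)=\big\||u|_j(t)\big\|,\qquad M_j(t)=\big\||u|_j(t)\big\|_{L^\infty}.
\]
We fix an integer $n\ge d+12$ and set $N=2n$, $n'=n+d+1$.

\begin{thm}\label{T2}
There are $\kappa,K,\ep_0>0$ such that, for $0<\ep\le\ep_0$,
\[
T_\ep>\kappa\ep^{-2}\qquad\text{and}\qquad E_N(t)\le K\ep\quad\text{for }0\le t\le\kappa\ep^{-2}.
\]
\end{thm}

\begin{rem}
No null condition or symmetry is assumed. We have not tried to make $N$ small.
\end{rem}

\subsection{The precise time scale and the asymptotic behavior}
For $k>0$ define matrices $\mathsf G_k(z)$ by $\nabla(e^{ikx_1}\psi(kx_3,e_1))=e^{ikx_1}\mathsf G_k(x_3)$, and put $\mathsf G_{-k}=\overline{\mathsf G_k}$. Let $\cT=\frac12W'''(0)$, extended as a complex trilinear form, and let
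\[
\Lambda(k_1,k_2,k_3)=\int_0^\infty\cT(\mathsf G_{k_1},\mathsf G_{k_2},\mathsf G_{k_3})\,dz .
\]
We regard a function of $\eta=k\theta$ as an amplitude $a(k,\theta)$, and extend it to $k<0$ by $a(-k,\theta)=\overline{a(k,\theta)}$. The amplitude equation, in which $\theta$ is a parameter, is
\begin{equation}\label{amp}
\begin{cases}
\displaystyle\partial_\tau a(k)=-ic_R^{-3/2}\sgn(k)\int_\R\Lambda(l,k-l,-k)\,a(l)\,a(k-l)\,dl,\\[2mm]
a|_{\tau=0}=a_0:=\sigma\cF_R(Du_0+iu_1),\qquad \sigma=e^{-i\pi/4}/(2\sqrt{2\pi}\,c_R).
\end{cases}
\end{equation}
Let $\tau_*$ be the supremum of the $\tau_0$ for which \eqref{amp}, integrated in $\tau$, has a solution in $L^\infty([0,\tau_0];X^N)$. We shall see that the solution is unique and that $\tau_*$ does not depend on $N$. Put
\[
\cI_\ep(t)=\int_0^t\|\nabla^2u(s)\|_{L^\infty}ds\quad(t<T_\ep),\qquad\cI_\ep(t)=\infty\quad(t\ge T_\ep).
\]

\begin{thm}\label{T3}
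We have $0<\tau_*\le\infty$ and
\[
\liminf_{\ep\to0}\ep^2T_\ep\ge\tau_*^2 .
\]
More precisely, the following hold.

{\rm(i)} Let $\tau_0<\tau_*$. There is $K$ such that, for small $\ep$, $E_N(t)\le K\ep$ and $\cI_\ep(t)\le K$ on $[0,\tau_0^2\ep^{-2}]$. Uniformly on this interval,
\begin{equation}\label{asym}
[u](t)=\ep e^{-itD}\Big(\Pi_B(Du_0+iu_1)+\sigma^{-1}\cF_R^*a(\ep\sqrt t)\Big)+o(\ep)\quad\text{in }L^2 .
\end{equation}

{\rm(ii)} If $\tau_*<\infty$, then $\cI_\ep(\tau_*^2\ep^{-2})\to\infty$ as $\ep\to0$. For every $K$ and all small $\ep$, the bound $E_N\le K\ep$ fails before the time $\tau_*^2\ep^{-2}$.
\end{thm}

To see that case (ii) occurs, write $\Lambda(j,l,-j-l)=jl\,m(j/l)$ for $j,l>0$. The function $m$ is real and smooth on $[0,\infty)$; see Section 5. If $m(0)\neq0$, put, for $0\le x\le1$,
\[
m_1(x)=\frac{m(x)}{m(0)},\qquad m_2(x)=(1-x)\,m_1\Big(\frac x{1-x}\Big),\qquad f_+=m_1-m_2,\qquad f_-=2-m_1-m_2 .
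\]
With $\mathcal Lf=f-xf'-x^2f''$, consider the condition
\begin{equation}\label{G}
m(0)\ne0,\qquad\int_0^1|\mathcal Lf_\pm|\,\frac{dx}x<1\quad\text{for both signs}.
\end{equation}

\begin{proposition}\label{P1}
If \eqref{G} holds and $a_0\ne0$, then $\tau_*<\infty$. Condition \eqref{G} is open in $(\lambda,\mu,\mathsf A,\mathsf B,\mathsf C)$. For given $\lambda,\mu,\mathsf A,\mathsf B$ it holds whenever $|\mathsf C|$ is large. It also holds for John's harmonic material {\rm\cite{John60}}
\begin{equation}\label{John}
W=\frac\lambda2\big(\tr(V-I)\big)^2+\mu\tr(V-I)^2,\qquad V=(I+2\mathsf e)^{1/2},
\end{equation}
with $\lambda=\mu$.
\end{proposition}

\begin{rem}
The data with $a_0=0$ form a proper closed subspace. The energy \eqref{John} is quadratic on symmetric $G$, so it satisfies the null condition of {\rm\cite{Agemi,Sid}}. Thus a material whose small solutions are global in $\R^3$ can lose the $O(\ep)$ energy bound at a time of order $\ep^{-2}$ in the half-space.
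\end{rem}

\begin{rem}
Part {\rm(ii)} shows that $\tau_*^2$ is the best constant for bounds that are uniform in $\ep$. It does not assert that $T_\ep$ is finite for a fixed $\ep$, and we do not prove this. Nor do we decide whether $\tau_*<\infty$ when \eqref{G} fails.
\end{rem}

\section{Proof of Theorem \ref{T1}}
We treat each family through its own plane wave representation. For body waves we need only bounds on the reflection coefficients, so their singularity at the critical angle does no harm. The proof of \eqref{KSS} is the Plancherel argument for local smoothing \cite{KPV}, with the glancing directions treated separately. For Rayleigh waves we use angular regularity, as is done for Strichartz estimates in \cite{Ste}.

The following eigenfunction expansion is due to Dermenjian and Guillot \cite{DG}. It takes the place of the Hodge decomposition.

\begin{Lemma}\label{exp}
Let $j\in\{P,SV,SH\}$ have speed $c_j=c_1,c_2,c_2$ respectively, and let $c_{j'}$ be the other speed. For $\xi=\rho\omega$, with $\omega$ in the lower unit hemisphere $S^2_-$, let
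\[
\Phi_j(x,\xi)=\sum_{\nu=1}^3e^{i\rho x\cdot\zeta_{j\nu}(\omega)}h_{j\nu}(\omega)
\]
be the incident plane wave of type $j$ and unit amplitude, plus its reflections at the free boundary. Here
\[
\zeta_{j1}=\omega,\qquad\zeta_{j2}=(\omega',-\omega_3),\qquad\zeta_{j3}=\big(\omega',(c_j^2/c_{j'}^2-|\omega'|^2)^{1/2}\big),
\]
and the root has nonnegative real and imaginary parts. Put $\cF_jf=(2\pi)^{-3/2}\int f\cdot\overline{\Phi_j}\,dx$. Then $(\cF_P,\cF_{SV},\cF_{SH},\cF_R)$ is unitary from $L^2(\R^3_+;\mathbb C^3)$ onto $L^2(\{\xi_3<0\})^3\oplus L^2(\R^2)$. It transforms $D$ into multiplication by $c_j|\xi|$ and $c_R|\eta|$.
\end{Lemma}

We have $h_{SH,3}=0$. The classical formulas for the $P$ and $SV$ reflection coefficients \cite[Section 5.2]{AR} have bounded numerators, and the numerator of $h_{j3}$ contains the factor $\omega_3$. Their denominator is
\[
(c_2^{-2}-2s^2)^2+4s^2(c_1^{-2}-s^2)^{1/2}(c_2^{-2}-s^2)^{1/2},\qquad s=|\omega'|/c_j\in[0,c_2^{-1}].
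\]
It vanishes only if both terms do, which is impossible since $\lambda>0$. Hence
\begin{equation}\label{h}
|h_{j\nu}|\lesssim1,\qquad|h_{j3}|\lesssim|\omega_3| .
\end{equation}
The kernel of $\cS\cF_j^*$ has the same form as $\Phi_j$, with coefficients that again satisfy \eqref{h}. We write $(\zeta,h)$ for any one of its terms.

\begin{Lemma}\label{arch}
For $y\in\R^3$ and $s\in\R$,
\[
\int_{S^2_-}|h(\omega)|\,\la y\cdot\re\zeta(\omega)-s\ra^{-2}d\omega\lesssim\la s\ra^{-1}.
\]
\end{Lemma}
\begin{proof}
We have $\int_{S^2}\la y\cdot\omega-s\ra^{-2}d\omega=2\pi\int_{-1}^1\la|y|\varrho-s\ra^{-2}d\varrho$. This is $O(\la s\ra^{-2})$ if $|y|\le|s|/2$, and $O(\la y\ra^{-1})$ always. This settles $\nu=1,2$. Let $\nu=3$. Where $\zeta$ is not real, $y\cdot\re\zeta=(y',0)\cdot\omega$, and the same bound applies. Where $\zeta$ is real, it runs over part of a sphere of radius $c_j/c_{j'}$. By \eqref{h}, $|h|d\omega\lesssim d\omega'$, and $d\omega'$ is at most the surface measure of that sphere.
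\end{proof}

\emph{Proof of \eqref{KSS}.} Fix $x_3$ and let $g=\cF_jf$. By Plancherel's theorem in $x'$, we must bound
\[
\int_{-\infty}^0e^{-ic_jt|\xi|}\,b(x_3,\xi)\,g(\xi)\,d\xi_3,\qquad|b|\lesssim1,
\]
in $L^2([0,T])$ for fixed $\xi'$. On the set $\xi_3^2\ge|\xi|/T$, take $|\xi|$ as the variable and use Plancherel's theorem in $t$. The square of the norm of this part is at most
\[
C\int_{\xi_3^2\ge|\xi|/T}\frac{|\xi|}{|\xi_3|}|g|^2d\xi_3\le CT^{1/2}\int|\xi|^{1/2}|g|^2d\xi_3 .
\]
On the remaining set, $|\xi_3|\le T^{-1}+(|\xi'|/T)^{1/2}$, so the integral of $|\xi|^{-1/2}$ over it is at most $3T^{-1/2}$. The Cauchy-Schwarz inequality gives the same bound for this part. Both bounds are uniform in $x_3$, and $\la x_3\ra^{-3/2}$ is integrable. This proves \eqref{KSS}.

\emph{Proof of \eqref{Str}.} Let $\chi\in C_0^\infty(0,\infty)$ be real and
\[
P(t)g(x)=\int e^{i\rho(x\cdot\zeta-c_jt)}h(\omega)\chi(\rho)g(\xi)\,d\xi .
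\]
The kernel of $P(t)P(s)^*$ has the phase $\rho(x\cdot\zeta-y\cdot\bar\zeta-c_j(t-s))$, whose imaginary part is nonnegative. Two integrations by parts in $\rho$ and Lemma \ref{arch} bound the kernel by $C\la t-s\ra^{-1}$. This function lies in $L^{p/2}(\R)$. By Young's inequality and the $TT^*$ argument, $P$ maps $L^2$ to $L^p_tL^\infty_x$. At frequency $\rho\sim\ell$, scaling multiplies the norm by $\ell^{3/2-1/p}$. Summing over dyadic $\ell$ gives \eqref{Str}.

\emph{Proof of \eqref{decay}.} The function $\rho\mapsto\rho^2\cF_jf(\rho\omega)$ is smooth on $[0,\infty)$ and vanishes to second order at $0$. It decreases rapidly with its derivatives, uniformly in $\omega$, because $A^if_0,A^if_1\in C_0^\infty(\R^3_+)$ for all $i$. Two integrations by parts in $\rho$ and Lemma \ref{arch} give \eqref{decay}.

\emph{Proof of \eqref{R1} and \eqref{R2}.} We use stationary phase on the circle \cite[Section 1.2]{Sog}. For $s>0$ and $\theta_0\in S^1$,
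\begin{equation}\label{sp}
\int_{S^1}e^{is\theta\cdot\theta_0}h(\theta)d\theta=\sum_\pm e^{\pm is}A_\pm(s),\qquad
A_\pm(s)=\Big(\frac{2\pi}s\Big)^{1/2}e^{\mp i\pi/4}h(\pm\theta_0)+O(s^{-1}),
\end{equation}
and $A_\pm^{(i)}(s)=O(\la s\ra^{-1/2-i})$. For $i\le2$ all constants are bounded by $C\|h\|_{C^{d_0}}$, with an absolute integer $d_0$. We take $d=d_0+3$.

Suppose first that $g=\cF_Rf$ is supported in $k\sim1$. Write $g=\sum_jg_j(k)e^{ij\theta}$ and $g_j(k)=\int e^{-iks}f_j(s)ds$. Insert a cutoff to $k\sim1$, apply \eqref{sp} to each term, and integrate by parts twice in $k$. By \eqref{psi} we get
\[
|\cS e^{-itD}\Pi_Rf|\lesssim e^{-cx_3}\la r\ra^{-1/2}\sum_\pm F(\pm r-c_Rt),\qquad F=\la\cdot\ra^{-2}*\sum_j\la j\ra^{d_0}|f_j| .
\]
Here $\|F\|_{L^2}\lesssim\sum_{j\le d_0+1}\|\partial_\theta^jg\|_{L^2}$, and $F(s)\lesssim F(s')$ for $|s-s'|\le1$. Therefore
\[
\la r\ra^{-1}F(\pm r-c_Rt)^2\lesssim\la r\ra^{-1}\int_{|s+c_Rt|\le r+1}F^2ds\lesssim\mathcal M(F^2)(-c_Rt),
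\]
where $\mathcal M$ is the Hardy-Littlewood maximal operator. We have $|\{\mathcal M(F^2)>\beta\}|\lesssim\beta^{-1}\|F\|_{L^2}^2$ and $\mathcal M(F^2)\lesssim\|F\|_{L^2}^2$. Integrating the distribution function gives
\[
\int_I\mathcal M(F^2)^{1/2}\lesssim|I|^{1/2}\|F\|_{L^2},\qquad\int_I\mathcal M(F^2)\lesssim\log(2+|I|)\|F\|_{L^2}^2 .
\]
At frequency $k\sim\ell$, scaling turns the constants in the $L^1(I)$ and $L^2(I)$ estimates into $\ell|I|^{1/2}$ and $\ell(\log(2+\ell|I|))^{1/2}$. The weight costs $\sup\la x_3\ra^{3/4}e^{-c\ell x_3}\lesssim1+\ell^{-3/4}$. The sum over dyadic $\ell$ converges thanks to the factor $\la k\ra^2$ in $X^d$. Theorem \ref{T1} is proved.

\section{Proof of Theorem \ref{T2}}
The energy inequality reduces the theorem to a bound for $\int M_n\,dt$. We split $u$ into a Rayleigh wave, a free body wave and a remainder, and show by Theorem \ref{T1} that only the first contributes to this integral.

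Put $Q(G)=W'(G)-W''(0)G$, and write $Q$ also for $Q(\nabla u)$. On matrix fields let $\widetilde\Omega G=(x_1\partial_2-x_2\partial_1)G+UG-GU$. Then $Z$ commutes with $\nabla$. By isotropy, the chain and Leibniz rules hold for $Z$ acting on $W'(\nabla u)$. The fields $Z$ are tangent to the boundary, so
\begin{equation}\label{weak}
\int_{\R^3_+}\partial_t^2Z^\alpha u\cdot\varphi+Z^\alpha\big(W'(\nabla u)\big):\nabla\varphi\,dx=0\qquad(\varphi\in H^1).
\end{equation}
In the dual of $H^1$ this reads
\begin{equation}\label{first}
(\partial_t+iD)[Z^\alpha u]=-iD\cR^*Z^\alpha Q .
\end{equation}
Thus $\nabla^*=D\cR^*$ contains both the divergence and the boundary condition.

\begin{Lemma}\label{en}
There are $\delta_1,C_0>0$ such that, if $\ep$ is small and $E_N\le\delta_1$ on $[0,T]$, then $M_{N-2}\lesssim E_N$ and, for $j\le N$,
\begin{gather}
\sum_{i+|\alpha|\le j}|\partial\partial_3^iZ^\alpha u|\lesssim|u|_j,\qquad\sum_{i+|\alpha|\le j}|\partial_3^iZ^\alpha Q|\lesssim|u|_{\lfloor j/2\rfloor}|u|_j,\label{normal}\\
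E_N(t)\le C_0\ep\exp\Big(C_0\int_0^tM_n\,ds\Big).\label{energy}
\end{gather}
\end{Lemma}
\begin{proof}
Denote the first sum in \eqref{normal} by $|u|_j^*$, and suppose that $|u|_n^*$ is small. The second sum is then at most $C|u|^*_{\lfloor j/2\rfloor}|u|_j^*$. In the linear part of \eqref{IBVP}, the coefficient of $\partial_3^2u$ is the invertible matrix $\mathrm{diag}(c_2^2,c_2^2,c_1^2)$. Differentiating the equation and using induction on the number of normal derivatives, we get $|u|_j^*\lesssim|u|_j+|u|_n^*|u|_j^*$. This gives \eqref{normal}. Sobolev's inequality then gives $|u|^*_{N-2}\lesssim E_N$, so the assumed smallness persists by continuity in $t$.

Let $v=Z^\alpha u$, $|\alpha|\le N$, and write $Z^\alpha(W'(\nabla u))=W''(\nabla u)\nabla v+F_\alpha$. The term $F_\alpha$ is at least quadratic, and for $\alpha\ne0$ it contains only $\nabla Z^\beta u$ with $|\beta|<|\alpha|$. Hence $|F_\alpha|+|\partial_tF_\alpha|\lesssim|u|_n|u|_N$. Taking $\varphi=\partial_tv$ in \eqref{weak}, we obtain
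\[
\frac d{dt}\int\tfrac12|\partial_tv|^2+\tfrac12W''(\nabla u)\nabla v:\nabla v+F_\alpha:\nabla v\,dx
=\int\tfrac12\partial_t\big(W''(\nabla u)\big)\nabla v:\nabla v+\partial_tF_\alpha:\nabla v\,dx .
\]
The right side is $O(M_nE_N^2)$. By Korn's inequality, the sum over $\alpha$ of the integrals on the left is comparable to $E_N^2$. Gronwall's inequality gives \eqref{energy}.
\end{proof}

For $K\ge2C_0$ let $T_\ep(K)$ be the supremum of the $T<T_\ep$ such that $E_N\le K\ep$ on $[0,T]$. For small $\ep$, Lemma \ref{en} and the local theorem show that $T_\ep(K)>1$. They also show that if $T_\ep(K)<\infty$, then $T_\ep(K)<T_\ep$ and $E_N(T_\ep(K))=K\ep$.

Next we give the inhomogeneous form of the estimates for body waves. Let $J=(1+A)^{-1}$.

\begin{Lemma}\label{inh}
If $y=\Pi_By$ and $(\partial_t+iD)y=-i\Pi_BJ^2D\cR^*(G'+G'')$ on $[0,T]$, then for $2<p<\infty$
\[
\|\cS y\|_{L^\infty_tL^2_x}+\|\cS y\|_{L^p_tL^\infty_x}\lesssim\|(1+A)y(0)\|+T^{1/4}\|\la x_3\ra^{3/4}G'\|_{L^2(S_T)}+\|G''\|_{L^1_tL^2_x}.
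\]
\end{Lemma}
\begin{proof}
The terms with $y(0)$ and $G''$ are handled by \eqref{Str} and Minkowski's inequality. Since $D^{5/4}J$ is bounded, the dual of \eqref{KSS} gives, for $t\le T$,
\[
\Big\|(1+A)\int_0^te^{isD}\Pi_BJ^2D\cR^*G'ds\Big\|\lesssim T^{1/4}\|\la x_3\ra^{3/4}G'\|_{L^2(S_T)} .
\]
This is the $L^\infty_tL^2_x$ bound. Together with \eqref{Str} it gives the $L^p_tL^\infty_x$ bound when the Duhamel integral is taken over all of $[0,T]$. Since $p>2$, the Christ-Kiselev lemma \cite{CK} allows us to restrict the integral to $s<t$.
\end{proof}

Let $u^0$ solve $\partial_t^2u^0+Au^0=0$ with the data of \eqref{IBVP}. We decompose
\[
u=u^R+u^L+w,\qquad u^R=\Pi_Ru,\quad u^L=\Pi_Bu^0,\quad w=\Pi_B(u-u^0),
\]
and put $\|w\|_{(j)}=\sup_{[0,T]}\||w|_j\|$. The projections commute with $Z$, and they are bounded for the norm $\|\nabla\cdot\|\simeq\|D\cdot\|$. So $|u^R|_N$, $|u^L|_N$ and $|w|_N$ are $O(E_N+\ep)$ in $L^2$. By \eqref{decay},
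\begin{equation}\label{uL}
|u^L|_N\lesssim\ep\la t\ra^{-1}.
\end{equation}
The Cauchy-Schwarz inequality in $\eta$ also gives
\begin{equation}\label{bern}
\|\cS\Pi_Rf\|_{L^\infty}\lesssim\|(1-\partial_1^2-\partial_2^2)f\| .
\end{equation}

\begin{proposition}\label{key}
There is $C_1$ with the following property. Let $K\ge2C_0$ and $\tau_1>0$, and let $\ep$ be small in terms of $K$ and $\tau_1$. If $1\le T\le\min(T_\ep(K),\tau_1^2\ep^{-2})$, then for every interval $I\subset[0,T]$
\begin{equation}\label{Mint}
\int_IM_n\,dt\le C_1\Big(1+|I|\sup_IE_{n'}^2\Big).
\end{equation}
Moreover $\|w\|_{(0)}\le C\ep^{5/4}$ and $\|w\|_{(n')}=o(\ep)$, with constants depending on $K$ and $\tau_1$.
\end{proposition}
\begin{proof}
We argue by continuity in $T$, under the assumption
\begin{equation}\label{boot}
\int_0^T\||w|_n\|_{L^\infty}dt\le\ep^{1/4}.
\end{equation}
For $T=1$ the left side is $O(K\ep)$, by Lemma \ref{en}, \eqref{uL} and \eqref{bern}.

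\emph{Step 1: the Rayleigh wave.} Under $\cF_R$, the operator $D$ becomes $c_Rk$, and $\partial_1,\partial_2,\widetilde\Omega$ become $i\eta_1,i\eta_2,\partial_\theta$. Thus, by \eqref{normal}, for $|\alpha|\le j\le n+4$,
\begin{equation}\label{source}
\|\cF_R[Z^\alpha u]\|_{X^d}\lesssim E_{j+d},\qquad\|\cF_RD\cR^*Z^\alpha Q\|_{X^d}\lesssim M_nE_{j+d+1}.
\end{equation}
Put $E^*=\sup_IE_{n'}$. For an interval $I'\subset I$, we apply Duhamel's formula to \eqref{first} from the left end of $I'$. By \eqref{R1},
\[
\int_{I'}\||u^R|_n\|_{L^\infty}dt\le C|I'|^{1/2}E^*\Big(1+\int_{I'}M_n\,dt\Big),
\]
where $C$ is independent of $K$ and $\tau_1$. Divide $I$ into at most $1+4C^2|I|(E^*)^2$ intervals with $C|I'|^{1/2}E^*\le\frac12$, and add the inequalities. By \eqref{uL} and \eqref{boot}, the contribution of $u^L+w$ to $\int_IM_n\,dt$ is at most $\frac12$ for small $\ep$. After absorbing $\frac12\int_IM_n\,dt$ we obtain \eqref{Mint}.

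In the rest of the proof, constants may depend on $K$ and $\tau_1$. We now have $\int_0^TM_n\,dt\lesssim1$. So \eqref{R2} and \eqref{source} give
\begin{equation}\label{uR2}
\|\la x_3\ra^{3/4}|u^R|_{n+4}\|_{L^2_tL^\infty_x}\lesssim\ep|\log\ep|^{1/2}.
\end{equation}

\emph{Step 2: smoothing the remainder.} The boundary condition is nonlinear, so $u$ need not lie in the domain of $A$. We therefore remove a quasi-static part. The function $\tilde u=u-u^0$ satisfies $\tilde u=J(1-\partial_t^2)\tilde u-J\nabla^*Q$. Using this twice, we get $w=w_1-w_2$, where
\[
w_1=\Pi_BJ^2(1-\partial_t^2)^2\tilde u,\qquad w_2=\Pi_B\big(J\nabla^*Q+J^2\nabla^*(1-\partial_t^2)Q\big).
\]
By elliptic regularity for the traction problem, $J\nabla^*$ maps $H^2$ to $H^3$, and $J$ is bounded on $H^3$. Writing $\Pi_B=I-\Pi_R$ and using Sobolev's inequality, \eqref{bern} and \eqref{normal}, we find
\begin{equation}\label{w2}
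\||w_2|_n\|_{L^2\cap L^\infty}\lesssim\sum_{i+|\beta|\le n+5}\|\partial_3^iZ^\beta Q\|\lesssim\ep M_n .
\end{equation}
For $|\alpha|\le n$, the function $y=[Z^\alpha w_1]$ satisfies the equation of Lemma \ref{inh} with $G'+G''=(1-\partial_t^2)^2Z^\alpha Q$. At $t=0$ all time derivatives of $\tilde u$ belong to $C_0^\infty(\R^3_+)$ and are $O(\ep^2)$. Hence $\|(1+A)y(0)\|\lesssim\ep^2$.

\emph{Step 3: decoupling.} Substitute $u=u^R+u^L+w$ into the quadratic part of $Q$. Let $G'$ collect the quadratic terms that contain $u^R$. Then
\begin{align*}
|G'|&\lesssim|u^R|_{n+4}\big(|u|_{n+4}+|u^R|_{n+4}\big),\\
|G''|&\lesssim|u^L|_{n+4}\big(|u^L|_{n+4}+|w|_{n+4}\big)+|w|_n|w|_{n+4}+|u|_n^2|u|_{n+4}.
\end{align*}
By \eqref{uR2}, \eqref{uL} and \eqref{boot},
\begin{equation}\label{GG}
T^{1/4}\|\la x_3\ra^{3/4}G'\|_{L^2(S_T)}+\|G''\|_{L^1_tL^2_x}\lesssim\ep^{3/2}|\log\ep|^{1/2}+\ep^{1/4}\|w\|_{(n+4)}.
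\end{equation}
Since $\|w\|_{(N)}\lesssim\ep$, Lemma \ref{inh} and \eqref{w2} give $\|w\|_{(0)}\lesssim\ep^{5/4}$.

Each field $Z_i$ satisfies the Landau inequality $\|Z_if\|^2\lesssim\|f\|(\|f\|+\|Z_i^2f\|)$ in the norm of $L^\infty([0,T];L^2)$. For $\partial_t$ this uses $T\ge1$, and the other fields generate unitary groups. Hence $\|w\|_{(j)}^2\lesssim\|w\|_{(j-1)}\|w\|_{(j+1)}$, and
\[
\|w\|_{(j)}\lesssim\|w\|_{(0)}^{1-j/N}\|w\|_{(N)}^{j/N}\lesssim\ep^{1+(1-j/N)/4}.
\]
In particular $\|w\|_{(n')}=o(\ep)$. As $n+4\le2N/3$, we also have $\|w\|_{(n+4)}\lesssim\ep^{13/12}$, so \eqref{GG} is $O(\ep^{4/3})$. Take $p=48/23$ in Lemma \ref{inh}. H\"older's inequality in $t$ and \eqref{w2} yield
\[
\int_0^T\||w|_n\|_{L^\infty}dt\lesssim T^{25/48}\ep^{4/3}+\ep\lesssim\ep^{7/24}.
\]
For small $\ep$ this improves \eqref{boot} by a factor $\frac12$, which closes the continuity argument.
\end{proof}

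Now take $K=2C_0e^{2C_0C_1}$ and $\kappa=K^{-2}$. Suppose that $T_\ep(K)\le\kappa\ep^{-2}$ with $\ep$ small. By \eqref{Mint}, the integral of $M_n$ over $[0,T_\ep(K)]$ is at most $2C_1$. Then \eqref{energy} gives $E_N(T_\ep(K))\le K\ep/2$, a contradiction. This proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}
We first show that, as long as $E_N=O(\ep)$, the rescaled Rayleigh wave converges to the solution of \eqref{amp}. This replaces the rough bound for $E_{n'}$ in \eqref{Mint} by a bound in terms of the amplitude, and allows us to continue $u$ for as long as the amplitude is regular.

For an amplitude $a(k)$ define the real matrix field
\[
\cG[a](q,z)=\int_\R e^{ikq}\mathsf G_k(z)a(k)\,dk,\qquad q\in\R,\ z\ge0,
\]
and put $(a,\chi)=\int_\R|k|a\bar\chi\,dk$ and $\|a\|_s^2=\int_\R|k|\la k\ra^{2s}|a|^2dk$. By Plancherel's theorem and the Cauchy-Schwarz inequality,
\begin{equation}\label{Gnorm}
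\sum_{i\le s}\|\partial_q^i\cG[a]\|_{L^2_{q,z}}\simeq\|a\|_s,\qquad\|\cG[a]\|_{L^\infty}\lesssim\|a\|_2 .
\end{equation}
Equation \eqref{amp} is equivalent to
\begin{equation}\label{ampweak}
(\partial_\tau a,\chi)=\frac1{2\pi c_R^{3/2}}\iint\cT\big(\cG[a],\cG[a],\partial_q\cG[\chi]\big)\,dq\,dz\qquad\text{for all }\chi .
\end{equation}
In particular $\|\partial_\tau a\|_s\lesssim\|a\|_{s+1}^2$ for $s\ge2$. A solution in $L^\infty([0,\tau_0];X^N)$ is thus Lipschitz in $X^0$ and continuous in $X^{N-1}$. It follows that $\partial_\theta^ja$ is continuous in $(\tau,\theta)$ for the norm $\|\cdot\|_{N-2-j}$. This justifies the energy estimates below.

\begin{Lemma}\label{ampl}
Solutions of \eqref{amp} in $L^\infty([0,\tau_0];X^N)$ are unique, and $(a,a)$ is conserved for each $\theta$. If $\tau_*<\infty$ and
\begin{equation}\label{crit}
\int_0^{\tau_*}\|\partial_q\cG[a]\|_{L^\infty_{q,\theta,z}}d\tau<\infty,
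\end{equation}
then $a$ is bounded in $X^{n'}$ on $[0,\tau_*)$.
\end{Lemma}
\begin{proof}
By the symmetry of $\cT$,
\begin{equation}\label{ibp}
2\iint\cT(\cG_1,\cG_2,\partial_q\cG_2)=-\iint\cT(\partial_q\cG_1,\cG_2,\cG_2).
\end{equation}
Taking $\chi=a$ in \eqref{ampweak} gives the conservation law. For the difference $b$ of two solutions $a,a'$, \eqref{ibp} gives $\frac d{d\tau}(b,b)\lesssim\|a+a'\|_3(b,b)$. This proves uniqueness.

Fix $\theta$ and let $s_0=n'+3\le N-3$. Take $\chi=k^{2i}a$, $i\le s_0$, and distribute the derivatives in $q$. We use \eqref{ibp} for the top order term. For the others we use the Gagliardo-Nirenberg inequality in $q$, with $z$ fixed. Passing to the equivalent norm $(\sum_{i\le s}\|k^ia\|_0^2)^{1/2}$, we get
\[
\frac d{d\tau}\|a\|_{s_0}\lesssim\|\partial_q\cG[a]\|_{L^\infty}\|a\|_{s_0}.
\]
Now let $a_j=\partial_\theta^ja$, $1\le j\le n'$, and $s=s_0-j\ge3$. Differentiating \eqref{ampweak} in $\theta$ and using \eqref{ibp} and \eqref{Gnorm}, we get in the same way
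\[
\frac d{d\tau}\|a_j\|_s\lesssim\|a\|_{s+1}\|a_j\|_s+\sum_{0<i<j}\|a_i\|_{s+1}\|a_{j-i}\|_{s+1}.
\]
By induction on $j$, all the norms $\|a_j\|_{s_0-j}$ are bounded on $[0,\tau_*)$, uniformly in $\theta$.
\end{proof}

Let $O_\theta$ be the rotation about the $x_3$-axis that takes $e_1$ to $\theta$. Applying \eqref{sp} to the formula for $\cF_R^*$, we find at the point $x=(r\theta,z)$
\begin{align}\label{far}
r^{1/2}\re\cR e^{-itD}\cF_R^*(a/\sigma)={}&O_\theta\,\cG[a(\cdot,\theta)](r-c_Rt,z)\,O_\theta^T\nonumber\\
&+O_{-\theta}\,\cG[\tilde a(\cdot,-\theta)](-r-c_Rt,z)\,O_{-\theta}^T+O(r^{-1/2}\|a\|_{X^d}),
\end{align}
where $\tilde a=i\sgn(k)a$. Indeed, the error is at most $Cr^{-1/2}\int_0^\infty k^{1/2}\|a(k,\cdot)\|_{C^{d_0}}dk$. We call the first two terms outgoing and incoming.

For $t=\tau^2\ep^{-2}$ define
\[
a^\ep(\tau)=\frac\sigma\ep\cF_Re^{itD}[u](t),\qquad
V^\ep(\tau,q,\theta,z)=\frac{(c_Rt)^{1/2}}\ep\,O_\theta^T\,\nabla u\big(t,(c_Rt+q)\theta,z\big)\,O_\theta .
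\]

\begin{proposition}\label{lim}
Fix $K$. Let $\ep\to0$ along a sequence, with $1\le T=\tau_\ep^2\ep^{-2}\le T_\ep(K)$ and $\tau_\ep\to\tau_0<\infty$. Then \eqref{amp} has a solution $a\in L^\infty([0,\tau_0];X^N)$. If $a^\ep$ and $a$ are continued as constants beyond $\tau_\ep$ and $\tau_0$, then
\begin{gather}
\sup_\tau\|a^\ep-a\|_{X^{N-1}}\to0,\label{c1}\\
V^\ep\to\cG[a]\quad\text{in }L^2_{\rm loc}\big((0,\tau_0)\times\R\times S^1\times[0,\infty)\big),\label{c2}\\
\sup_{[0,T]}E_{n'}\le C_2\ep\Big(1+\sup_\tau\|a\|_{X^{n'}}\Big)+o(\ep),\label{c3}
\end{gather}
where $C_2$ is independent of $K$ and $\tau_0$.
\end{proposition}
\begin{proof}
By uniqueness it is enough to argue along a subsequence.

\emph{Step 1: the weak limit.} The functions $a^\ep$ are bounded in $X^N$, and $a^\ep(0)=a_0$. For $\chi\in C_0^\infty(\R^2\setminus\{0\})$ let $\varphi$ be the real linear wave with $[\varphi]=e^{-itD}\cF_R^*(\chi/\sigma)$. By \eqref{sp} and integration by parts in $k$,
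\begin{equation}\label{test}
|\nabla\partial_t\varphi|\lesssim\la t\ra^{-1/2}e^{-cx_3}\la r-c_Rt\ra^{-2}.
\end{equation}
The real part of the $L^2$ product of $[u]$ and $[\varphi]$ is $4\pi c_R^2\ep\int_{S^1}(a^\ep,\chi)d\theta$. By \eqref{first}, its derivative in $t$ is $-\int Q:\nabla\partial_t\varphi\,dx$. Hence
\begin{equation}\label{pair}
\frac d{d\tau}\int_{S^1}(a^\ep,\chi)\,d\theta=-\frac{\sqrt t}{2\pi c_R^2\ep^2}\int_{\R^3_+}Q:\nabla\partial_t\varphi\,dx .
\end{equation}
The right side is bounded, since $\|Q\|_{L^1}\lesssim\ep^2$. By the Arzel\`a-Ascoli theorem, a subsequence of $a^\ep$ converges weakly in $X^N$, uniformly in $\tau$, to some $a\in L^\infty X^N$ with $a(0)=a_0$.

\emph{Step 2: proof of \eqref{c2}.} Fix a compact set, on which $\tau\ge\tau'>0$. There $t\to\infty$ and $r/(c_Rt)\to1$. By \eqref{uL}, the contribution of $u^L$ to $V^\ep$ is $O(t^{-1/2})$. By Proposition \ref{key}, that of $w$ is $O(\ep^{1/4})$ in $L^2$. To $u^R$ we apply \eqref{far} with $a^\ep$ in place of $a$. The error term tends to zero. The value of $\cG[a^\ep]$ at a point is a bounded linear functional of $a^\ep\in X^3$, uniformly in the point. So the outgoing term converges to $\cG[a]$ pointwise and boundedly.

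The incoming term is evaluated at $-2c_Rt-q$. For a time-independent amplitude $g$ and fixed $q$, its norm in $L^2(dt\,d\theta\,dz)$ is $O(\|g\|_{X^0})$, by \eqref{Gnorm}. By \eqref{first}, \eqref{source} and \eqref{Mint},
\[
\int_0^T\|\partial_ta^\ep\|_{X^0}dt\lesssim\int_0^TM_n\,dt\lesssim1 .
\]
Minkowski's inequality shows that the incoming term of $a^\ep$ is $O(1)$ in $L^2(dt\,d\theta\,dz)$, uniformly in $q$. Since $d\tau\le\ep^2dt/(2\tau')$, it is $O(\ep)$ in $L^2$ of our compact set. This proves \eqref{c2}.

\emph{Step 3: the equation.} Integrate \eqref{pair} over a compact subinterval of $(0,\tau_0)$. We have $Q(G):G'=\cT(G,G,G')+O(|G|^3|G'|)$, and the last term contributes $O(\ep)$. By \eqref{test}, the region $|r-c_Rt|+x_3\ge R$ contributes $O(R^{-2})$, uniformly in $\ep$. In the remaining region, $dx=r\,dq\,d\theta\,dz$, and \eqref{far} gives
\[
(c_Rt)^{1/2}O_\theta^T\,\nabla\partial_t\varphi\,O_\theta\to-c_R\partial_q\cG[\chi]\quad\text{uniformly}.
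\]
Use \eqref{c2} and the isotropy of $\cT$, let $\ep\to0$, and then let $R\to\infty$. We obtain \eqref{ampweak}, integrated in $\tau$ and $\theta$. As $\chi$ is arbitrary, $a$ solves \eqref{amp}.

\emph{Step 4: strong convergence.} Conservation of $\int\frac12|\partial_tu|^2+W(\nabla u)\,dx$ gives $\|[u](t)\|^2=\|[u](0)\|^2+O(\ep^3)$. Proposition \ref{key} gives $\|\Pi_B[u](t)\|=\|\Pi_B[u](0)\|+O(\ep^{5/4})$. Hence, uniformly in $\tau$,
\[
\|a^\ep(\tau)\|_{X^0}\to\|a_0\|_{X^0}=\|a(\tau)\|_{X^0},
\]
where the equality comes from Lemma \ref{ampl}. The curve $a(\tau)$ is compact in $X^0$. So the uniform weak convergence becomes uniform convergence in $X^0$, and interpolation gives \eqref{c1}.

Finally, we use \eqref{first} to eliminate time derivatives from $\cF_R[Z^\alpha u]$. This gives
\[
\||u^R|_{n'}\|\le C\ep\|a^\ep\|_{X^{n'}}+O(\ep^2),
\]
with $C$ independent of $K$. We also have $\||u^L|_{n'}\|\le C\ep$ and $\|w\|_{(n')}=o(\ep)$. This proves \eqref{c3}.
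\end{proof}

\begin{Lemma}\label{cont}
For all $L,\tau_1>0$ there are $K,\delta>0$ with the following property. Suppose that $0<\tau_0\le\tau_1$ and that \eqref{amp} has a solution in $L^\infty([0,\tau_0];X^N)$ with $\|a\|_{X^{n'}}\le L$. Then $T_\ep(K)\ge(\tau_0+\delta)^2\ep^{-2}$ for small $\ep$.
\end{Lemma}
\begin{proof}
Put $L'=C_2(1+L)+1$ and $K=2C_0\exp\big(C_0C_1(3+\tau_1^2L'^2)\big)$. Choose $\delta$ so that $\delta(2\tau_1+\delta)K^2\le1$. Suppose the claim fails along a sequence $\ep\to0$, and let $t_0=\min(T_\ep(K),\tau_0^2\ep^{-2})$. Along a subsequence, $\ep\sqrt{t_0}$ converges. By \eqref{c3} and uniqueness, $E_{n'}\le L'\ep$ on $[0,t_0]$ for small $\ep$. Apply \eqref{Mint} on $[0,t_0]$ with this bound, and on $[t_0,T_\ep(K)]$ with the bound $E_{n'}\le K\ep$. We get
\[
\int_0^{T_\ep(K)}M_n\,dt\le C_1(1+\tau_1^2L'^2)+2C_1 .
\]
Then \eqref{energy} gives $E_N(T_\ep(K))\le K\ep/2$, a contradiction.
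\end{proof}

We can now finish the proof. Theorem \ref{T2} and Proposition \ref{lim} give $\tau_*>0$. Let $\tau_0<\tau_*$. Lemma \ref{cont} gives the energy bound in (i), and with it the lower bound for $T_\ep$. The bound for $\cI_\ep$ follows from \eqref{normal} and \eqref{Mint}. Formula \eqref{asym} follows from \eqref{c1} and $\|w\|_{(0)}\lesssim\ep^{5/4}$.

Now let $\tau_*<\infty$. Suppose that \eqref{crit} holds. By Lemma \ref{ampl} we can use Lemma \ref{cont} with $\tau_1=\tau_*$ and the same $L$ for all $\tau_0<\tau_*$. Choose $\tau_0>\tau_*-\delta$. Proposition \ref{lim} then gives a solution of \eqref{amp} on $[0,\tau_0+\delta]$, contrary to the definition of $\tau_*$. So the integral in \eqref{crit} is infinite. In view of \eqref{Gnorm}, this also shows that $\tau_*$ is independent of $N$.

Fix $\tau_0<\tau_*$. By \eqref{c2}, every sequence $\ep\to0$ has a subsequence along which $V^\ep(\tau)\to\cG[a(\tau)]$ in $L^2_{\rm loc}$ for almost every $\tau<\tau_0$. For such $\tau$,
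\[
\|\partial_q\cG[a(\tau)]\|_{L^\infty}\le C\liminf\ep^{-1}t^{1/2}\|\nabla^2u(t)\|_{L^\infty}.
\]
Since $\ep^{-1}t^{1/2}d\tau=\frac12dt$, Fatou's lemma gives
\[
\int_0^{\tau_0}\|\partial_q\cG[a]\|_{L^\infty}d\tau\le C\liminf_{\ep\to0}\cI_\ep(\tau_0^2\ep^{-2}).
\]
Letting $\tau_0\to\tau_*$, we obtain $\cI_\ep(\tau_*^2\ep^{-2})\to\infty$. If $T_\ep(K)\ge\tau_*^2\ep^{-2}$ held along a sequence, then \eqref{Mint} would bound $\cI_\ep(\tau_*^2\ep^{-2})$ along that sequence. This proves (ii), and with it Theorem \ref{T3}.

\section{Proof of Proposition \ref{P1}}
This section is needed only to show that case (ii) of Theorem \ref{T3} is not empty. We derive a Riccati inequality for the maximum of a function built from the amplitude. Differentiating a maximum is a device of Constantin and Escher \cite{CE}. The Mellin transform was used to prove positivity of a nonlocal term by C\'ordoba, C\'ordoba and Fontelos \cite{CCF}.

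By \eqref{psi}, for $k>0$ we have $\mathsf G_k=k(e^{-\gamma_1kz}\Gamma_1+e^{-\gamma_2kz}\Gamma_2)$ with constant matrices $\Gamma_1,\Gamma_2$. Therefore
\begin{equation}\label{Lam}
|\Lambda(k_1,k_2,k_3)|\lesssim\frac{|k_1k_2k_3|}{|k_1|+|k_2|+|k_3|},
\end{equation}
and $m(x)$ is a linear combination of the functions
\[
\frac{1+x}{(\gamma_{i_1}+\gamma_{i_3})x+\gamma_{i_2}+\gamma_{i_3}},\qquad i_1,i_2,i_3\in\{1,2\}.
\]
The reflection $x_1\to-x_1$ takes $\mathsf G_k$ to $\overline{\mathsf G_k}$ and preserves $\cT$. So $\Lambda$ is real and even. By symmetry, $m(x)=m(1/x)$. It follows that $f_\pm$ are smooth on $[0,1]$, with $f_\pm(0)=0$ and $f_\pm'(1)=1$.

\begin{Lemma}\label{pos}
Assume \eqref{G}, and write $x=\min(j,l)/\max(j,l)$. There is $c>0$ such that, for real $P\in L^1(0,\infty)$,
\[
\iint f_\pm(x)P(j)P(l)\,dj\,dl\ge c\iint xP(j)P(l)\,dj\,dl=2c\int_0^\infty\rho\Big(\int_\rho^\infty\frac{P(k)}kdk\Big)^2d\rho .
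\]
\end{Lemma}
\begin{proof}
The equality follows from $x=\min(j,l)^2/(jl)$. In the variables $\log j,\log l$ the two kernels are convolutions with $F(s)=f_\pm(e^{-|s|})$ and with $e^{-|s|}$. We have $F-F''=2\delta_0+(\mathcal Lf_\pm)(e^{-|s|})$. By \eqref{G}, $\widehat F(\xi)\ge2c/(1+\xi^2)$ for some $c>0$. Since $2/(1+\xi^2)$ is the Fourier transform of $e^{-|s|}$, the inequality follows.
\end{proof}

Assume \eqref{G}, and suppose that $\tau_*=\infty$. Fix $\theta$ with $a_0(\cdot,\theta)\ne0$. For $k>0$ write $a=i\sgn(m(0))\,b$, and put $c_0=c_R^{-3/2}|m(0)|$. Equation \eqref{amp} becomes
\begin{equation}\label{beq}
\frac{\partial_\tau b(k)}{c_0}=\int_0^kj(k-j)m_1\Big(\frac j{k-j}\Big)b(j)b(k-j)\,dj-2\int_0^\infty jk\,m_1\Big(\frac jk\Big)\overline{b(j)}b(j+k)\,dj .
\end{equation}
The definition of $a_0$ gives $|b(0,k)|\lesssim k^{1/2}$. By \eqref{Lam} and the conservation of $(a,a)$, we have $|\partial_\tau b(k)|\lesssim k$. Hence
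\begin{equation}\label{low}
|b(\tau,k)|\lesssim k^{1/2}+\tau k .
\end{equation}
Moreover $kb$ is continuous in $\tau$ with values in $L^1$. By \eqref{beq}, $b$ is $C^1$ in $\tau$ with values in $L^1$. So
\[
B(\tau,q)=\re\int_0^\infty b(\tau,k)e^{ikq}dk
\]
is $C^1$ and tends to zero as $|q|\to\infty$. The function $\beta(\tau)=\sup_qB(\tau,q)$ is locally Lipschitz.

We claim that $\beta(0)>0$. Since $b(0,k)\to0$ as $k\to0$, we have $\int B(0,q)e^{-\delta q^2}dq\to0$ as $\delta\to0$. If $B(0,\cdot)\le0$, this forces $B(0,\cdot)=0$, contrary to the choice of $\theta$.

For fixed $q$ write $kb(k)e^{ikq}=P_1(k)+iP_2(k)$, so that $\partial_qB=-\int P_2\,dk$. Multiply \eqref{beq} by $e^{ikq}$, integrate in $k$ and take the real part. With $x$ as in Lemma \ref{pos}, we obtain
\[
c_0^{-1}\partial_\tau B=\iint(m_1-m_2)(x)P_1(j)P_1(l)\,dj\,dl-\iint(m_1+m_2)(x)P_2(j)P_2(l)\,dj\,dl .
\]
Adding $2(\partial_qB)^2$ to both sides gives
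\[
c_0^{-1}\partial_\tau B+2(\partial_qB)^2=\iint f_+(x)P_1(j)P_1(l)\,dj\,dl+\iint f_-(x)P_2(j)P_2(l)\,dj\,dl .
\]
Suppose that $\beta(\tau)>0$ and that $\beta'(\tau)$ exists. At a maximum point $q$ we have $\partial_qB=0$ and $\partial_\tau B=\beta'$. By Lemma \ref{pos},
\[
\beta'\ge c\int_0^\infty\rho\Big(\beta-\re\int_0^\rho b\,e^{ikq}dk\Big)^2d\rho .
\]
Thus $\beta$ is nondecreasing. By \eqref{low}, there is $\delta>0$ such that $\int_0^\rho|b|dk\le\beta(0)/2$ for $\rho\le\delta(1+\tau)^{-1/2}$. Hence $\beta'\ge c'\beta^2/(1+\tau)$ almost everywhere, with $c'>0$. This gives $1/\beta(0)\ge c'\log(1+\tau)$ for all $\tau$, which is absurd. So $\tau_*<\infty$.

It remains to verify \eqref{G} in the stated cases. Since $f_\pm(0)=0$, the integrals in \eqref{G} are continuous in $f_\pm\in C^2[0,1]$. So the condition is open. By \eqref{psi}, $\tr\mathsf G_k$ is a nonzero real multiple of $|k|e^{-\gamma_1|k|z}$. The term $\frac{\mathsf C}3(\tr G)^3$ therefore adds a constant to $m$, which is a nonzero multiple of $\mathsf C$. As $|\mathsf C|\to\infty$ we get $m_1\to1$ and $f_\pm\to x$ in $C^2$. Since $\mathcal Lx=0$, condition \eqref{G} holds for large $|\mathsf C|$.

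Finally, consider \eqref{John}. The matrices $\mathsf G_k$ have entries only in the $(1,3)$ block. For such $G$, with $\varpi=G_{13}-G_{31}$,
\[
\tr V=1+\big((2+\tr G)^2+\varpi^2\big)^{1/2},\qquad\tr V^2=|I+G|^2 .
\]
So the cubic part of $W$ is $\frac14(\lambda+\mu)\varpi^2\tr G$. For $\mathsf G_k$, the quantity $\varpi$ is a nonzero real multiple of $ike^{-\gamma_2|k|z}$. With $\varrho=(\gamma_1+\gamma_2)/(2\gamma_2)$ and $y=x/(1+x)^2$, integration in $z$ gives $m(0)\neq0$ and
\[
m_1=-\frac1\varrho+\frac{1+x}{\varrho x+1}+\frac{1+x}{\varrho+x}=1-\frac{b_1y}{1+b_2y},\qquad b_2=\frac{(\varrho-1)^2}\varrho,\quad b_1=\Big(1+\frac1\varrho\Big)b_2 .
\]
For $\lambda=\mu$ we have $c_R^2=(2-2/\sqrt3)\mu$ and $\varrho=1+1/\sqrt3$. Thus $b_1<0.35$ and $b_2<0.22$. Expanding in powers of $b_2$,
\[
f_\pm=x-b_1\sum_{i\ge1}(-b_2)^{i-1}\big(\pm y^i-x^i(1-x)^{i+1}\big).
\]
Direct differentiation gives
\begin{align*}
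\mathcal Ly^i&=(1-i^2)y^i+(4i^2+2i)y^{i+1},\\
x^{-1}\mathcal L\big(x^i(1-x)^{i+1}\big)&=\big(x(1-x)\big)^{i-1}\Big((1-i^2)(1-x)^2+(i+1)(2i+1)x(1-x)-i(i+1)x^2\Big).
\end{align*}
We have $y\le\frac14$, $x(1-x)\le\frac14$, and $\int_0^1y\,dx/x=\int_0^16y^2dx/x=\frac12$. It follows that
\[
\int_0^1|\mathcal Ly^i|\frac{dx}x\le\frac12i^24^{1-i},\qquad\int_0^1\big|\mathcal L\big(x^i(1-x)^{i+1}\big)\big|\frac{dx}x\le\frac{6i^2+5i-1}6\,4^{1-i}\le\frac53i^24^{1-i}.
\]
Therefore
\[
\int_0^1|\mathcal Lf_\pm|\frac{dx}x\le0.35\cdot\frac{13}6\sum_{i\ge1}i^2(0.055)^{i-1}=0.35\cdot\frac{13}6\cdot\frac{1.055}{0.945^3}<0.95 .
\]
This verifies \eqref{G} and proves Proposition \ref{P1}.

\end{document}
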